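\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The Zakharov system below the ground state]{Scattering below the ground state for the energy-critical Zakharov system without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every solution to the four dimensional Zakharov system with $H^{1} \times L^{2}$ data below the ground state scatters. This was known for radial data. In three dimensions we remove the radial assumption from the blowup or growup theorems of Merle and of Guo, Nakanishi, and Wang. The proofs combine a localized interaction Morawetz identity with the fact, proved here at every energy, that an almost periodic solution cannot travel faster than sound on average.
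\end{abstract}
\maketitle

\section{Introduction}
The Zakharov system \cite{Z}, in first order form and with the speed of sound scaled to one, is
\begin{equation}\label{1.1}
i u_{t} + \Delta u = (\re V) u, \qquad i V_{t} + |\nabla| V = -|\nabla| |u|^{2}, \qquad (u, V)(0) = (u_{0}, V_{0}),
\end{equation}
where $u, V : I \times \R^{d} \rightarrow \mathbb{C}$. The ion density $n = \re V$ solves $n_{tt} - \Delta n = \Delta |u|^{2}$. We take $d \in \{3, 4\}$ and data in the energy space $\cH = H^{1}(\R^{d}) \times L^{2}(\R^{d})$. The flow conserves the mass $M(u) = \int |u|^{2} dx$ and the energy
\begin{equation}\label{1.2}
E(u, V) = \int \Big( |\nabla u|^{2} - \frac{1}{2} |u|^{4} + \frac{1}{2} \big| V + |u|^{2} \big|^{2} \Big) dx.
\end{equation}
Many authors use one half of \eqref{1.2}.

Local well-posedness in $\cH$ is due to \cite{BC}, \cite{GTV} when $d = 3$, and to \cite{CHN1} when $d = 4$. By a solution we always mean the one constructed in those papers. It belongs to $C(I; \cH)$ on a maximal interval $I = (T^{-}, T^{+})$. The flow is continuous and preserves regularity, so on each compact subinterval the solution is a limit in $C_{t} \cH$ of smooth solutions.

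\begin{definition}[Scattering]
A global solution scatters if there are $(u_{\pm}, V_{\pm}) \in \cH$ with
\begin{equation}\label{1.3}
\lim_{t \rightarrow \pm \infty} \big( \| u(t) - e^{it \Delta} u_{\pm} \|_{H^{1}} + \| V(t) - e^{it |\nabla|} V_{\pm} \|_{L^{2}} \big) = 0.
\end{equation}
\end{definition}

Setting $V = -|u|^{2}$ in the first equation gives the focusing cubic NLS, which is energy-critical when $d = 4$. Its ground state $W(x) = (1 + |x|^{2}/8)^{-1}$ gives a static solution $(W, -W^{2})$ of \eqref{1.1}, with finite energy and infinite mass. Put $\sigma = \| \nabla W \|_{L^{2}} = \| W^{2} \|_{L^{2}}$. The sharp Sobolev inequality \cite{A}, \cite{T} reads
\begin{equation}\label{1.4}
\sigma \| f \|_{L^{4}(\R^{4})}^{2} \leq \| \nabla f \|_{L^{2}(\R^{4})}^{2}.
\end{equation}
The data lie below the ground state if
\begin{equation}\label{1.5}
E(u_{0}, V_{0}) < E(W, -W^{2}) = \frac{\sigma^{2}}{2}, \qquad \| V_{0} \|_{L^{2}} \leq \sigma.
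\end{equation}

For the energy-critical NLS, scattering below the ground state was proved for radial data in \cite{KM}. The symmetry assumption was removed in \cite{KV} for $d \geq 5$, in \cite{D2} for $d = 4$, and recently in \cite{SZ} for $d = 3$. For \eqref{1.1} with $d = 4$, small data scatter by \cite{BGHN}. For large data, Candy, Herr, and Nakanishi \cite{CHN2} proved the first assertion below, and Guo and Nakanishi \cite{GN} proved the second.

\begin{theorem}\label{t1}
Let $d = 4$ and let $(u_{0}, V_{0}) \in \cH$ satisfy \eqref{1.5}. Then the solution is global. If the data are radial, then it scatters.
\end{theorem}

Scattering has been conjectured for all data satisfying \eqref{1.5}. Candy \cite{C} reduced the conjecture to the exclusion of solutions whose orbits are precompact modulo translations, and to our knowledge that step has remained open. Our main result completes it.

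\begin{theorem}\label{t2}
Let $d = 4$ and let $(u_{0}, V_{0}) \in \cH$ satisfy \eqref{1.5}. Then the solution to \eqref{1.1} scatters.
\end{theorem}

The method also applies to blowup in three dimensions. Let $Q$ be the positive radial solution in $H^{1}(\R^{3})$ of $-\Delta Q + Q = Q^{3}$, and consider data with
\begin{equation}\label{1.6}
M(u_{0}) E(u_{0}, V_{0}) < M(Q) E(Q, -Q^{2}), \qquad K(u_{0}) := \| \nabla u_{0} \|_{L^{2}}^{2} - \frac{3}{4} \| u_{0} \|_{L^{4}}^{4} < 0.
\end{equation}
All data of negative energy satisfy \eqref{1.6}. Merle \cite{M} proved that radial solutions of negative energy blow up in finite or infinite time, and Guo, Nakanishi, and Wang \cite{GNW} extended this to radial data satisfying \eqref{1.6}. For the cubic NLS the corresponding nonradial statement is in \cite{HR}, where the Zakharov problem is named as a motivation, and finite time blowup is now known \cite{Y}.

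\begin{theorem}\label{t3}
Let $d = 3$ and let $(u_{0}, V_{0}) \in \cH$ satisfy \eqref{1.6}. Then
\begin{equation}\label{1.7}
\limsup_{t \nearrow T^{+}} \| \nabla u(t) \|_{L^{2}} = \limsup_{t \searrow T^{-}} \| \nabla u(t) \|_{L^{2}} = \infty.
\end{equation}
\end{theorem}

\begin{remark}
Neither theorem assumes symmetry or spatial decay. Theorem \ref{t3} does not decide whether $T^{\pm}$ are finite.
\end{remark}

Our starting point is the argument of Dodson \cite{D3} for the mass-critical NLS, which builds on \cite{D1} and \cite{CKSTT}. There a localized interaction Morawetz identity is applied to an almost periodic solution. A Galilean transformation removes the term that is quadratic in the momentum, and a sharp inequality gives a sign to what remains.

For \eqref{1.1} this removes only the Schr\"odinger momentum. The system has neither Galilean nor Lorentz invariance, and one is left with the product of the wave momentum and the velocity of the solution. The threshold conditions give no bound on that velocity, because the mass may be small.

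We use two observations to control this product. First, an almost periodic solution has average speed at most one, since a supersonic concentration of mass would emit long sound waves at a positive rate. Second, when the speed is at most one, the virial estimates of \cite{GN} and \cite{GNW} can be strengthened enough to absorb the extra term. In four dimensions this comes down to $\sqrt{13} < 4$. The mechanism behind the first observation is Cherenkov radiation. In other models it underlies the nonexistence of supersonic traveling waves \cite{G} and Hamiltonian friction \cite{FG}.

\section{A preliminary reduction}
\begin{definition}[Almost periodic solution]
A solution on $\R$ is almost periodic if $u \neq 0$ and there is $x : \R \rightarrow \R^{d}$ such that
\begin{equation}\label{2.1}
\{ (u, V)(t, \cdot + x(t)) : t \in \R \} \quad \text{is precompact in } \cH.
\end{equation}
\end{definition}

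We use the main theorem of \cite{C} in the following form.

\begin{theorem}[Candy]\label{t4}
Let $d = 4$. If some solution satisfying \eqref{1.5} does not scatter, then there is an almost periodic solution satisfying \eqref{1.5}.
\end{theorem}

The corresponding reduction for Theorem \ref{t3} is proved in Section 6. Both theorems then follow from a rigidity statement.

\begin{theorem}\label{t5}
There is no almost periodic solution satisfying \eqref{1.5} when $d = 4$, and none satisfying \eqref{1.6} when $d = 3$.
\end{theorem}

Until the end of Section 5, $(u, V)$ is a fixed almost periodic solution of mass $M > 0$, and implicit constants may depend on it. Write $V = n + im$ with $n, m$ real, and set
\begin{equation}\label{2.2}
\rho = |u|^{2}, \qquad p = \im(\bar{u} \nabla u), \qquad \nu = n + \rho, \qquad w = -\nabla |\nabla|^{-1} m.
\end{equation}
The field $w$ is curl free, $\| w \|_{L^{2}} = \| m \|_{L^{2}}$, and the wave equation gives
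\begin{equation}\label{2.3}
n_{t} = -|\nabla| m = -\dv w, \qquad m_{t} = |\nabla| \nu, \qquad w_{t} = -\nabla \nu.
\end{equation}
For smooth solutions, summing over repeated indices,
\begin{equation*}
\aligned
\partial_{t} (2 p_{j}) &= -4 \partial_{k} \re(\partial_{j} u \, \partial_{k} \bar{u}) + \partial_{j} \Delta \rho - 2 \rho \partial_{j} n, \\
\partial_{t} (2 n w_{j}) &= -2 \partial_{k} (w_{j} w_{k}) + \partial_{j} (|w|^{2} - n^{2}) - 2 n \partial_{j} \rho.
\endaligned
\end{equation*}
Since $n^{2} + 2 n \rho = \nu^{2} - \rho^{2}$, the mass density $\rho$ and the momentum density $g = 2p + 2nw$ obey
\begin{equation}\label{2.4}
\partial_{t} \rho + 2 \dv p = 0, \qquad \partial_{t} g_{j} + \partial_{k} T_{jk} = \partial_{j} \Delta \rho,
\end{equation}
where
\begin{equation}\label{2.5}
T_{jk} = 4 \re(\partial_{j} u \, \partial_{k} \bar{u}) + 2 w_{j} w_{k} + \delta_{jk} (\nu^{2} - \rho^{2} - |w|^{2}).
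\end{equation}
Each of $\rho$, $p$, $g$, $T_{jk}$ is a continuous function of $(u, V) \in \cH$ with values in $L^{1}$. By approximation, \eqref{2.4} holds in the sense of distributions for every solution in $\cH$. In particular, the total momentum
\begin{equation}\label{2.6}
P = 2 P_{S}(t) + 2 P_{W}(t), \qquad P_{S} = \int p \, dx, \qquad P_{W} = \int n w \, dx,
\end{equation}
is conserved.

The Riesz transforms are bounded on $L^{2}$ and commute with translations. Hence \eqref{2.1} and Sobolev embedding imply
\begin{equation}\label{2.7}
\lim_{R \rightarrow \infty} \sup_{t} \int_{|x - x(t)| > R} \big( \rho + \rho^{2} + |\nabla u|^{2} + n^{2} + |w|^{2} \big) dx = 0.
\end{equation}
Fix a smooth radial $\chi$ with $0 \leq \chi \leq 1$, equal to one on $|z| \leq 1$ and to zero on $|z| \geq 2$. Let $\zeta^{R}(z) = z \chi(z/R)$.

\begin{lemma}\label{l1}
The center $x(t)$ can be chosen Lipschitz. Moreover, uniformly as $t - s \rightarrow \infty$,
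\begin{equation}\label{2.8}
x(t) - x(s) = \frac{2}{M} \int_{s}^{t} P_{S}(\tau) d\tau + o(t - s).
\end{equation}
\end{lemma}
\begin{proof}
Choose $R_{0}$ so that $B(x(t), R_{0})$ contains more than three quarters of the mass at each time $t$. By \eqref{2.4},
\begin{equation*}
\Big| \frac{d}{d\tau} \int \chi\Big(\frac{x - x(s)}{R}\Big) \rho(\tau, x) dx \Big| \lesssim \frac{1}{R}.
\end{equation*}
If $R = R_{0} + C|t - s|$ with $C$ large, then $B(x(s), 2R)$ contains at least half of the mass at time $t$, so it meets $B(x(t), R_{0})$. Thus $|x(t) - x(s)| \lesssim 1 + |t - s|$. Replace $x$ by the linear interpolation of its values at the integers. The change is bounded, so \eqref{2.1} is preserved, and the new center is Lipschitz.

For \eqref{2.8} we use a truncated center of mass, as in \cite{DHR}. Take $R = C(t - s)$, with $C$ so large that $|x(\tau) - x(s)| \leq R/2$ on $[s, t]$. Let $Z(\tau) = \int \zeta^{R}(x - x(s)) \rho(\tau, x) dx$. By \eqref{2.4} and \eqref{2.7}, uniformly on $[s, t]$,
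\begin{equation*}
|Z(\tau) - M(x(\tau) - x(s))| \lesssim \int \min \{ |x - x(\tau)|, R \} \rho(\tau, x) dx = o(R), \qquad Z'(\tau) = 2 P_{S}(\tau) + o(1).
\end{equation*}
Integrating the second relation proves \eqref{2.8}.
\end{proof}

The proof of Theorem \ref{t5} is divided according to the largest average speed,
\begin{equation}\label{2.9}
c_{\ast} = \limsup_{L \rightarrow \infty} \, \sup_{t \in \R} \frac{|x(t + L) - x(t)|}{L} < \infty.
\end{equation}

\section{Proof of Theorem \ref{t5} when $c_{\ast} > 1$}
This case requires no condition on the energy.

\begin{theorem}\label{t6}
Every almost periodic solution in dimension $d = 3$ or $d = 4$ has $c_{\ast} \leq 1$.
\end{theorem}

\begin{proof}
Suppose $c_{\ast} > 1$. There are intervals $I_{k} = [\alpha_{k}, \beta_{k}]$ and a vector $v$ with
\begin{equation}\label{3.1}
|I_{k}| \rightarrow \infty, \qquad \frac{x(\beta_{k}) - x(\alpha_{k})}{|I_{k}|} \rightarrow v, \qquad |v| = c_{\ast}.
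\end{equation}
We will construct a free wave whose pairing with $\rho$ over $I_{k}$ is comparable to $|I_{k}|$, and then show that the same pairing is $O(|I_{k}|^{1/2})$. The parameters are chosen in the following order: $\epsilon$ small, $L$ large, $\delta$ small, $k$ large. Implicit constants do not depend on them unless indicated.

\medskip
\noindent\emph{Step 1: good times.} Let $q(t) = (x(t + L) - x(t))/L$, with $L$ so large that $|q(t)| \leq |v| + \epsilon^{4}$ for all $t$. Since $x$ is Lipschitz,
\begin{equation}\label{3.2}
\int_{s}^{t} q(\tau) d\tau = x(t) - x(s) + O(L).
\end{equation}
So the mean of $q$ over $I_{k}$ tends to $v$. Expanding the square,
\begin{equation*}
\limsup_{k \rightarrow \infty} \frac{1}{|I_{k}|} \int_{I_{k}} |q - v|^{2} dt \leq (|v| + \epsilon^{4})^{2} - |v|^{2} \lesssim \epsilon^{4}.
\end{equation*}
Write $I = I_{k}$ with $k$ large, so that $\int_{I} |q - v| dt \lesssim \epsilon^{2} |I|$. Let $G$ be the closed set of points of $I$ at which the Hardy--Littlewood maximal function of $1_{I} |q - v|$ is at most $\epsilon$, where we use the uncentered maximal function. The weak type inequality gives $|I \setminus G| \lesssim \epsilon |I|$, so $|G| \geq |I|/2$. If $\delta L$ is sufficiently small compared with $\epsilon$, then \eqref{3.2} yields
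\begin{equation}\label{3.3}
\delta |x(t) - x(s) - (t - s) v| \leq \epsilon (1 + \delta |t - s|), \qquad s \in G, \quad t \in I.
\end{equation}
By \eqref{2.7}, we may also require that
\begin{equation}\label{3.4}
\sup_{t} \int \min \{ 1, \delta |x - x(t)| \} \rho(t, x) dx \leq \epsilon.
\end{equation}

\medskip
\noindent\emph{Step 2: the test wave.} Fix a nonzero radial $\psi \geq 0$ in $C_{c}^{\infty}(\{ 1 < |\xi| < 2 \})$, and let
\begin{equation*}
\Gamma(\tau, z) = \int \psi(\xi) e^{-i \tau |\xi| - i z \cdot \xi} d\xi.
\end{equation*}
Put $\gamma = (1 + |v|)/2 > 1$. The dispersive estimate for the wave equation gives decay of order $(d - 1)/2 \geq 1$, and outside the light cone the phase has no critical point. Thus
\begin{equation}\label{3.5}
|\Gamma(\tau, z)| + |\nabla_{z} \Gamma(\tau, z)| \lesssim
\begin{cases}
(1 + |\tau|)^{-1} & \text{for all } z, \\
(1 + |\tau|)^{-3} & \text{if } |z| \geq \gamma |\tau| - 1.
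\end{cases}
\end{equation}
The function $|\xi| + v \cdot \xi$ has no critical point. Since $|v| > 1$, it vanishes on a cone, along which its gradient has length $(|v|^{2} - 1)^{1/2}$. The coarea formula and Fourier inversion give
\begin{equation}\label{3.6}
\kappa := \int_{\R} \Gamma(\tau, \tau v) d\tau = \frac{2 \pi}{(|v|^{2} - 1)^{1/2}} \int_{|\xi| + v \cdot \xi = 0} \psi \, dS > 0.
\end{equation}
Define
\begin{equation}\label{3.7}
\phi(t, x) = \delta \int_{G} \Gamma\big( \delta(t - s), \delta(x - x(s)) \big) ds.
\end{equation}
We claim that
\begin{equation}\label{3.8}
|\phi(t, x)| + \delta^{-1} |\nabla \phi(t, x)| \lesssim 1 \qquad \text{on } I \times \R^{d}.
\end{equation}

Fix $(t, x)$, let $s_{0}$ be a point of $G$ nearest to $t$, and put $z = \delta(x - x(s_{0}) - (t - s_{0}) v)$. For $s \in G$ write $\tau = \delta(t - s)$. Then $\delta |s - s_{0}| \leq 2 |\tau|$, and \eqref{3.3} applied to $s$ and $s_{0}$ gives
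\begin{equation*}
|\delta(x - x(s)) - (z + \tau v)| \leq \epsilon (1 + 2 |\tau|).
\end{equation*}
Assume $\epsilon \leq \min \{ 1, (|v| - 1)/8 \}$. If $|z| \leq (|v| - 1) |\tau|/4$ or $|z| \geq 2 |v| |\tau|$, then $|z + \tau v| \geq (\gamma + 2 \epsilon) |\tau|$. For these $\tau$ the second bound in \eqref{3.5} applies, and it is integrable. All other $\tau$ satisfy
\begin{equation*}
\frac{|z|}{2 |v|} < |\tau| < \frac{4 |z|}{|v| - 1}.
\end{equation*}
The integral of $|\tau|^{-1}$ over this range is bounded independently of $z$. This proves \eqref{3.8}.

\medskip
\noindent\emph{Step 3: the lower bound.} Let $t \in I$, $s \in G$, and $\tau = \delta(t - s)$. By \eqref{3.3}, the segment joining $\tau v$ to $\delta(x(t) - x(s))$ has length at most $\epsilon (1 + |\tau|)$ and lies in the region $|z| \geq \gamma |\tau| - 1$. So \eqref{3.5} implies
\begin{equation*}
\Gamma\big( \tau, \delta(x(t) - x(s)) \big) = \Gamma(\tau, \tau v) + O\big( \epsilon (1 + |\tau|)^{-2} \big).
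\end{equation*}
Also,
\begin{equation*}
\delta \int_{I} \Gamma\big( \delta(t - s), \delta(t - s) v \big) dt = \kappa + O\big( (1 + \delta \operatorname{dist}(s, \partial I))^{-2} \big).
\end{equation*}
Integrating over $s \in G$,
\begin{equation*}
\int_{I} \phi(t, x(t)) dt = \kappa |G| + O(\epsilon |I| + \delta^{-1}).
\end{equation*}
By \eqref{3.4} and \eqref{3.8}, $\int \rho(t, x) \phi(t, x) dx = M \phi(t, x(t)) + O(\epsilon)$. Hence, for $\epsilon$ small and $k$ large,
\begin{equation}\label{3.9}
\Big| \int_{I} \int \rho \phi \, dx dt \Big| \geq \frac{\kappa M}{4} |I|.
\end{equation}

\medskip
\noindent\emph{Step 4: the upper bound.} With the convention $\hat{f}(\xi) = \int e^{-ix \cdot \xi} f(x) dx$,
\begin{equation}\label{3.10}
\int_{I} \int \rho \phi \, dx dt = \delta \int \psi(\xi) F_{1}(\xi) F_{2}(\xi) d\xi,
\end{equation}
where
\begin{equation*}
F_{1}(\xi) = \int_{I} e^{-i \delta t |\xi|} \hat{\rho}(t, \delta \xi) dt, \qquad F_{2}(\xi) = \int_{G} e^{i \delta s |\xi| + i \delta x(s) \cdot \xi} ds.
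\end{equation*}
The second equation of \eqref{1.1} says that $\partial_{t} (e^{-it|\xi|} \hat{V}) = i |\xi| e^{-it|\xi|} \hat{\rho}$. Therefore
\begin{equation*}
\int \psi |F_{1}|^{2} d\xi \lesssim \delta^{-d-2} \sup_{t} \| V(t) \|_{L^{2}}^{2}.
\end{equation*}
By \eqref{3.8},
\begin{equation*}
\int \psi |F_{2}|^{2} d\xi = \delta^{-1} \int_{G} \phi(t, x(t)) dt \lesssim \delta^{-1} |I|.
\end{equation*}
The Cauchy--Schwarz inequality now bounds \eqref{3.10} by $C(\delta) |I|^{1/2}$. This contradicts \eqref{3.9} as $k \rightarrow \infty$.
\end{proof}

\section{Proof of Theorem \ref{t5} when $c_{\ast} \leq 1$ and $d = 4$}
We first derive averaged identities valid in both dimensions. Define the bounded functions of time
\begin{equation}\label{4.1}
X = \| \nabla u \|_{L^{2}}^{2}, \quad r = \| \rho \|_{L^{2}}, \quad a = \| \nu \|_{L^{2}}, \quad b = \| m \|_{L^{2}}, \quad N = \| n \|_{L^{2}}.
\end{equation}
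They satisfy
\begin{equation}\label{4.2}
2E = 2X - r^{2} + a^{2} + b^{2}, \qquad |N - r| \leq a, \qquad |P_{W}| \leq bN.
\end{equation}
Let
\begin{equation}\label{4.3}
\Theta = \int T_{jj} \, dx = 4X + d(a^{2} - r^{2}) - (d - 2) b^{2}, \qquad D = b^{2} - \langle \nu, n \rangle,
\end{equation}
where $\langle \cdot, \cdot \rangle$ is the $L^{2}$ inner product. Write $\Av f = \frac{1}{T} \int_{0}^{T} f(t) dt$.

\begin{lemma}\label{l2}
Suppose $c_{\ast} \leq 1$. As $T \rightarrow \infty$, $\Av D \rightarrow 0$ and
\begin{equation}\label{4.4}
-2 \Av (bN) - o(1) \leq \Av \Theta \leq \Av \Big( \frac{4 |P_{S}|^{2}}{M} + 2bN \Big) + o(1).
\end{equation}
\end{lemma}
\begin{proof}
Let $\Pi$ be the Fourier projection onto $R^{-1} \leq |\xi| \leq R$. By \eqref{2.3},
\begin{equation*}
\frac{d}{dt} \langle m, |\nabla|^{-1} \Pi n \rangle = \langle \nu, \Pi n \rangle - \langle m, \Pi m \rangle.
\end{equation*}
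By \eqref{2.1}, the right side tends to $-D$ as $R \rightarrow \infty$, uniformly in $t$. The differentiated quantity is $O(R)$. Averaging, and letting $T \rightarrow \infty$ before $R \rightarrow \infty$, gives $\Av D \rightarrow 0$.

Next consider the interaction Morawetz functional
\begin{equation}\label{4.5}
\mathcal{M}_{R}(t) = \int \int \rho(t, y) \, \zeta^{R}(x - y) \cdot g(t, x) \, dx dy = O(R).
\end{equation}
It pairs the mass of $u$ with the momentum of the whole system. By \eqref{2.4},
\begin{equation}\label{4.6}
\aligned
\frac{d}{dt} \mathcal{M}_{R} = \int \int \partial_{k} \zeta^{R}_{j}(x - y) \big[ \rho(y) T_{jk}(x) - 2 p_{k}(y) g_{j}(x) \big] dx dy \\
- \int \int (\Delta \dv \zeta^{R})(x - y) \rho(x) \rho(y) dx dy.
\endaligned
\end{equation}
The last integral is $O(R^{-2})$. The matrix $\partial_{k} \zeta^{R}_{j}(x - y)$ is uniformly bounded, and it equals $\delta_{jk}$ when $x$ and $y$ both lie in $B(x(t), R/2)$. So \eqref{2.7} shows that \eqref{4.6} tends to $M \Theta - 2 P_{S} \cdot P$ as $R \rightarrow \infty$, uniformly in $t$. Since $P$ is constant, averaging as before gives
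\begin{equation}\label{4.7}
\Av \Theta = v_{T} \cdot P + o(1), \qquad v_{T} = \frac{2}{M} \Av P_{S}.
\end{equation}
Using the conservation of $P$ a second time, $P = 2 \Av P_{S} + 2 \Av P_{W}$. Hence
\begin{equation}\label{4.8}
\Av \Theta = \frac{4}{M} |\Av P_{S}|^{2} + 2 v_{T} \cdot \Av P_{W} + o(1).
\end{equation}
Lemma \ref{l1} gives $|v_{T}| \leq c_{\ast} + o(1) \leq 1 + o(1)$. Now \eqref{4.4} follows from $0 \leq |\Av P_{S}|^{2} \leq \Av |P_{S}|^{2}$ and $|P_{W}| \leq bN$.
\end{proof}

\begin{remark}
The instantaneous velocity $2 P_{S}(t)/M$ may be supersonic. It is the conservation of $P$ that allows us to replace it by its average.
\end{remark}

Now let $d = 4$ and assume \eqref{1.5}. Put $\eta = (\sigma^{2} - 2E)^{1/2} > 0$. By \eqref{1.4}, $X \geq \sigma r$. As in \cite{GN}, inserting this in \eqref{4.2} gives
\begin{equation}\label{4.9}
a^{2} + b^{2} + \eta^{2} \leq (\sigma - r)^{2}.
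\end{equation}
In particular $|\sigma - r| \geq \eta$. If $r(0) > \sigma$, then $\| V_{0} \|_{L^{2}} \geq r(0) - a(0) > \sigma$, contrary to \eqref{1.5}. By continuity, $r(t) \leq \sigma - \eta$ for all $t$. Also $r_{0} := \inf_{t} r(t) > 0$, by \eqref{2.1} and $M > 0$.

The term $|P_{S}|^{2}/M$ is removed by a Galilean factor, as in \cite{D3}. For $\xi = P_{S}(t)/M$, \eqref{1.4} gives
\begin{equation}\label{4.10}
X - \frac{|P_{S}|^{2}}{M} = \| \nabla (e^{-ix \cdot \xi} u) \|_{L^{2}}^{2} \geq \sigma r.
\end{equation}
Consider
\begin{equation*}
\Psi = \Theta + 3D - \frac{4 |P_{S}|^{2}}{M} - 2bN.
\end{equation*}
The combination $\Theta + 3D$ is the virial expression used for radial solutions in \cite{GN}. Lemma \ref{l2} implies $\limsup_{T \rightarrow \infty} \Av \Psi \leq 0$. On the other hand, $\langle \nu, n \rangle = a^{2} - \langle \nu, \rho \rangle$ and $N \leq a + r$, so by \eqref{4.10},
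\begin{equation}\label{4.11}
\aligned
\Psi &= 4 \Big( X - \frac{|P_{S}|^{2}}{M} - r^{2} \Big) + a^{2} + b^{2} + 3 \langle \nu, \rho \rangle - 2bN \\
&\geq 4 r (\sigma - r) + (a - b)^{2} - r (3a + 2b).
\endaligned
\end{equation}
By the Cauchy--Schwarz inequality and \eqref{4.9}, $3a + 2b \leq \sqrt{13} \, (\sigma - r)$. Therefore, at every time,
\begin{equation}\label{4.12}
\Psi \geq (4 - \sqrt{13}) \, r (\sigma - r) \geq (4 - \sqrt{13}) \, r_{0} \eta > 0.
\end{equation}
This contradiction proves Theorem \ref{t5} when $d = 4$. Together with Theorem \ref{t4}, it proves Theorem \ref{t2}. $\Box$

\section{Proof of Theorem \ref{t5} when $c_{\ast} \leq 1$ and $d = 3$}
Let $\mu = M(Q) \| Q \|_{L^{4}}^{4}$. The Pohozaev identity $K(Q) = 0$ gives $M(Q) E(Q, -Q^{2}) = \mu/4$. In the notation \eqref{4.1}, the sharp Gagliardo--Nirenberg inequality \cite{W} is
\begin{equation}\label{5.1}
\frac{M X}{\mu} \geq \frac{3}{4} \Big( \frac{M r^{2}}{\mu} \Big)^{2/3}.
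\end{equation}
Consequently, for any $f \in H^{1}(\R^{3})$,
\begin{equation}\label{5.2}
f \neq 0, \quad K(f) \leq 0 \qquad \Longrightarrow \qquad M(f) \| f \|_{L^{4}}^{4} \geq \mu.
\end{equation}
If a solution with $u \neq 0$ has $K(u(t)) = 0$ at some time, then $E \geq X - r^{2}/2 = r^{2}/4 \geq \mu/(4M)$. Thus $K$ cannot vanish when $ME < \mu/4$. In particular \eqref{1.6} is preserved by the flow, whether or not the solution is almost periodic.

Now assume that the almost periodic solution satisfies \eqref{1.6}, and let
\begin{equation*}
\Phi = \Theta + D + 2bN.
\end{equation*}
By Lemma \ref{l2}, $\liminf_{T \rightarrow \infty} \Av \Phi \geq 0$. Since $2 \langle \nu, n \rangle = a^{2} + N^{2} - r^{2}$, eliminating $X$ by \eqref{4.2} gives
\begin{equation}\label{5.3}
\Phi = 4E - \frac{1}{2} \big[ r^{2} - a^{2} + (N - 2b)^{2} \big].
\end{equation}

Divide $X$, $E$, $\Phi$ by the constant $\mu/M$, and divide $r$, $a$, $b$, $N$ by its square root, keeping the same letters. Then $E < 1/4$, $r \geq 1$, and $X \geq \frac{3}{4} r^{4/3}$. By \eqref{4.2},
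\begin{equation}\label{5.4}
a^{2} + b^{2} \leq \omega(r) := \frac{1}{2} + r^{2} - \frac{3}{2} r^{4/3}.
\end{equation}
We claim that
\begin{equation}\label{5.5}
r^{2} - a^{2} + (N - 2b)^{2} \geq 2.
\end{equation}
By \eqref{5.4}, $r^{2} - a^{2} \geq \frac{3}{2} r^{4/3} - \frac{1}{2}$. This proves the claim when $r^{4/3} \geq 5/3$.

Otherwise, write $r = 1 + h$ with $0 \leq h < 1$. We have $\omega(1) = \omega'(1) = 0$. For $1 \leq s \leq r$ we have $s^{-2/3} \geq 3/5$, so
\begin{equation*}
\omega''(s) = 2 - \frac{2}{3} s^{-2/3} \leq \frac{8}{5}.
\end{equation*}
Hence $a^{2} + b^{2} \leq \frac{4}{5} h^{2}$, and the Cauchy--Schwarz inequality gives $a + 2b \leq 2h$. It follows that
\begin{equation*}
N - 2b \geq r - a - 2b \geq 1 - h > 0.
\end{equation*}
By convexity, $\frac{3}{2} r^{4/3} - \frac{1}{2} \geq 1 + 2h$. The left side of \eqref{5.5} is therefore at least $1 + 2h + (1 - h)^{2} \geq 2$, as claimed.

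By \eqref{5.3} and \eqref{5.5}, $\Phi \leq 4E - 1 < 0$ at every time. This contradicts the lower bound on $\Av \Phi$ and finishes the proof of Theorem \ref{t5}. $\Box$

\section{Proof of Theorem \ref{t3}}
Let $d = 3$. We show that a bounded solution satisfying \eqref{1.6} produces an almost periodic one. The use of a minimal object for this purpose follows \cite{HR}, but here no nonlinear profile decomposition is needed.

We use two known facts. The first comes from the local theory \cite{BC}, \cite{GTV}. For data of $\cH$ norm at most $B$, the solution exists on $[-T(B), T(B)]$. On that interval it is bounded, in terms of $B$, in a Bourgain space in which it is unique.

The second is the translation profile decomposition \cite{HK}. If $f_{k}$ is bounded in $H^{1}(\R^{3})$, then along a subsequence there is an at most countable family of nonzero functions $f^{j}$ and points $x_{k}^{j}$ such that
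\begin{equation}\label{6.1}
f_{k}(\cdot + x_{k}^{j}) \rightharpoonup f^{j}, \qquad |x_{k}^{i} - x_{k}^{j}| \rightarrow \infty \quad (i \neq j), \qquad \| f_{k} \|_{L^{4}}^{4} \rightarrow \sum_{j} \| f^{j} \|_{L^{4}}^{4}.
\end{equation}

The system is invariant under $(u, V)(t) \mapsto (\bar{u}, \bar{V})(-t)$, so it suffices to consider positive times. Suppose that $\| \nabla u(t) \|_{L^{2}}$ is bounded on $[0, T^{+})$. Conservation of mass and energy then gives $\| (u, V)(t) \|_{\cH} \leq B$ for some $B$, and hence $T^{+} = \infty$. Put
\begin{equation*}
M_{0} = M(u_{0}), \qquad E_{0} = \max \{ E(u_{0}, V_{0}), 0 \},
\end{equation*}
so that $M_{0} E_{0} < \mu/4$. Call a solution $(\tilde{u}, \tilde{V})$ admissible on an interval if, throughout that interval,
\begin{equation}\label{6.2}
\| (\tilde{u}, \tilde{V}) \|_{\cH} \leq B, \qquad 0 < M(\tilde{u}) \leq M_{0}, \qquad E(\tilde{u}, \tilde{V}) \leq E_{0}, \qquad K(\tilde{u}) \leq 0.
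\end{equation}
By the observation following \eqref{5.2}, the last condition need only be checked at one time, and admissible solutions satisfy \eqref{1.6}. Let $\cA$ be the set of solutions that are admissible on $\R$.

\begin{lemma}\label{l3}
Let $(u_{k}, V_{k})$ be admissible on $[-k, k]$. Along a subsequence, there are $x_{k} \in \R^{3}$ such that $(u_{k}, V_{k})(0, \cdot + x_{k})$ converges weakly in $\cH$ to the initial value of an element of $\cA$.
\end{lemma}
\begin{proof}
Apply \eqref{6.1} to $f_{k} = u_{k}(0)$. By \eqref{5.2}, $\| f_{k} \|_{L^{4}}^{4} \geq \mu/M_{0}$, so there is at least one profile. After a diagonal extraction, $V_{k}(0, \cdot + x_{k}^{j}) \rightharpoonup V^{j}$ for each $j$. By Rellich's theorem, the corresponding translates of $V_{k}(0) + |f_{k}|^{2}$ converge weakly to $V^{j} + |f^{j}|^{2}$.

Use weak lower semicontinuity for the positive terms of $E$ and $K$ on the balls $B(x_{k}^{j}, R)$. Any finite number of these balls are disjoint for large $k$. Use \eqref{6.1} for the negative terms. Letting $R$ and the number of balls tend to infinity,
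\begin{equation}\label{6.3}
\sum_{j} E(f^{j}, V^{j}) \leq E_{0}, \qquad \sum_{j} K(f^{j}) \leq 0.
\end{equation}
If some profile has negative energy, then it also has $K < 0$, and we select it. Otherwise all the energies lie in $[0, E_{0}]$, and we select a profile with $K \leq 0$. In both cases the selected profile satisfies \eqref{6.2}. Let $x_{k}$ be its translation parameter.

It remains to show that the solution with this profile as data is global and has norm at most $B$. The translated solutions are bounded in $\cH$, and their time derivatives are bounded in $H^{-1} \times H^{-1}$. By the Arzel\`a--Ascoli and Rellich theorems, a subsequence converges weakly in $\cH$ at each $t \in \R$, with the first components converging in $L^{4}_{loc}$ locally uniformly in time. This is enough to pass to the limit in \eqref{1.1}. The limit has norm at most $B$ at every time. On each interval of length $2T(B)$ it inherits the bound in the Bourgain space, so by uniqueness it is the solution given by the local theory.
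\end{proof}

Applying Lemma \ref{l3} to $(u, V)(\cdot + k)$ shows that $\cA$ is not empty. Applying it to a sequence that minimizes the mass shows that the infimum $M_{\ast}$ of the mass on $\cA$ is attained. Let $\cA_{\ast}$ be the set of elements of $\cA$ with mass $M_{\ast}$. This set is invariant under time translation.

Now apply Lemma \ref{l3} to any sequence in $\cA_{\ast}$. The weak limit belongs to $\cA$ and has mass at most $M_{\ast}$, so its mass equals $M_{\ast}$. Hence the translates of $u_{k}(0)$ converge strongly in $L^{2}$, and by interpolation in $L^{4}$. By \eqref{1.2}, the energy of the limit is then at most the lower limit of the energies. Moreover, if the energies converge to the energy of the limit, then the convergence is strong in $\cH$.

The energy is bounded below on $\cA_{\ast}$, so it attains its minimum there, at some solution $(u_{\ast}, V_{\ast})$. Given any sequence $t_{k}$, apply the preceding paragraph to $(u_{\ast}, V_{\ast})(\cdot + t_{k})$. By minimality the energy cannot drop in the limit. Thus a subsequence of $(u_{\ast}, V_{\ast})(t_{k}, \cdot + x_{k})$ converges strongly in $\cH$, and the limit has mass $M_{\ast} > 0$.

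Finally, choose $x(t)$ to maximize $\int_{B(x, 1)} |u_{\ast}(t)|^{2}$ over $x \in \R^{3}$. Along such a subsequence $x(t_{k}) - x_{k}$ is bounded, since the maxima are bounded below and the translated densities are tight. Therefore \eqref{2.1} holds, and $(u_{\ast}, V_{\ast})$ is an almost periodic solution satisfying \eqref{1.6}. This contradicts Theorem \ref{t5}, and Theorem \ref{t3} follows. $\Box$

\end{document}
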